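# Davenport's problem over ℚ: a proof of Müller's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs of polynomials over $\mathbb Q$ that have the same value set modulo almost every prime. Such polynomials differ by a rational linear substitution, apart from one family built from the Dickson polynomials of degree 8. This solves a problem posed by Davenport in the 1960s and proves a conjecture of Müller. The result was previously known for composition length at most two.

## 1. Introduction

Nonconstant polynomials $f,g\in\mathbb Q[X]$ form a *Davenport pair* if $f(\mathbb F_p)=g(\mathbb F_p)$ for all but finitely many primes $p$. Davenport asked for all such pairs; see [Fr12] for the history. Let $D_d(X,a)$ be the Dickson polynomial, defined by $D_d(\omega+a/\omega,a)=\omega^d+(a/\omega)^d$. Thus $D_d(X,0)=X^d$.

**Theorem 1.1.** *Nonconstant $f,g\in\mathbb Q[X]$ form a Davenport pair if and only if one of the following holds.*

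1. *$g=f\circ\lambda$ for a linear $\lambda\in\mathbb Q[X]$.*
2. *There are $h\in\mathbb Q[X]$, $a\in\mathbb Q$ and linear $\lambda_1,\lambda_2\in\mathbb Q[X]$ with*
$$f=h\circ D_8(X,a)\circ\lambda_1,\qquad g=h\circ D_8(\sqrt2\,X,a)\circ\lambda_2 .$$

**Corollary 1.2.** *Let $f,g\in\mathbb Q[X]$ be nonconstant.*

* *(a) If they form a Davenport pair, then they take each value equally often on every finite field of sufficiently large characteristic.*
* *(b) If they form a Davenport pair, and either $8\nmid\deg f$ or both are monic, then alternative 1 holds.*
* *(c) If $f(\mathbb Q_p)=g(\mathbb Q_p)$ for every prime $p$, then alternative 1 holds.*

**Previous results.** Fried [Fr73] proved that alternative 1 holds when $f$ is indecomposable. Müller [Mü98] extended this to compositions of two indecomposable polynomials. The pair $(X^8,16X^8)$ is classical. Müller found the Dickson examples and showed that there are no others in degree 8 (see [Fr12, §2.2]). Theorem 1.1 is Müller's conjecture, in the form recorded in [Fr12, Conj. 7.26]. What is new here is that the list is complete for arbitrary composition length. Over other number fields there are further pairs [Fr73, Mü97, Mü98], which we do not classify.

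Behajaina, König and Neftin recently determined when a composition of two indecomposable polynomials has large monodromy [BKN1]. They used this to decide when $f(X)-g(Y)$ is reducible [BKN2], and König then completed the Hilbert–Siegel problem over $\mathbb Q$ [Kö]. For a nonlinear Davenport pair $f(X)-g(Y)$ is reducible, but reducibility constrains only the outermost composition factors. Davenport's problem requires control of all of them.

**Method.** Induction reduces the problem to $f=h\circ u$ and $g=h\circ v$, with $u,v$ indecomposable and $h$ arbitrary. As in [BKN1, BKN2], we study the kernel of $\operatorname{Mon}(f)\to\operatorname{Mon}(h)$. We do not determine this kernel. Instead we test the Davenport condition on its cosets through elements with few fixed points. Most of these elements come from the decomposition group at infinity, as in Fried's branch cycle argument. This produces radicals inside the splitting field of $h(X)-t$, and §4 restricts such radicals for every $h\in\mathbb Q[X]$.

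No computer calculations are used. The classification of finite simple groups enters only through statement (M) below.

## 2. Preliminaries

### 2.1 Roots and multipliers

Let $\Omega$ be the algebraic closure of $\mathbb Q(t)$ in the field of Puiseux series in $1/t$ over $\bar{\mathbb Q}\subset\mathbb C$. Put $A=\operatorname{Gal}(\Omega/\mathbb Q(t))$ and $\Gamma=\operatorname{Gal}(\Omega/\bar{\mathbb Q}(t))$. Let $\sigma\in\Gamma$ send $t^{1/m}$ to $\zeta_mt^{1/m}$, where $\zeta_m=e^{2\pi i/m}$. Subscripts on groups denote stabilisers.

An element of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ with cyclotomic character $\mu\in\prod_p\mathbb Z_p^\times$ acts on coefficients. We call it a *multiplier* and denote it by $\mu$. When we specify a multiplier, **all components not mentioned equal $-1$**. Complex conjugation is denoted by $\tau$.

By the *roots* of a polynomial $h$ we mean the roots of $h(X)-t$ in $\Omega$. They generate a field $\Omega_h$ over $\bar{\mathbb Q}(t)$, with Galois group $G_h$. If $h$ is monic of degree $m$, its roots are $z_j=\zeta_m^jt^{1/m}+\cdots$ for $j\in\mathbb Z/m$. They satisfy
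$$\sigma z_j=z_{j+1},\qquad \mu z_j=z_{\mu j},\tag{2.1}$$
the latter whenever $\mu$ fixes the coefficients of $h$.

### 2.2 Composition factors

Decompositions $h=h_1\circ r$ correspond to block systems of $G_h$. The blocks are the *fibres* of $r$ over the roots $w_j$ of $h_1$. By (2.1) they are the cosets of a subgroup of $\mathbb Z/m$. Hence a right factor is determined by its degree, up to a linear map, and the degrees of right factors are closed under gcd and lcm. If $h\in\mathbb Q[X]$ is monic, we take $h_1,r\in\mathbb Q[X]$ monic, so that $r(z_j)=w_j$.

The *kernel of $r$* is the subgroup of $G_h$ that stabilises every fibre. It contains $\rho=\sigma^{\deg h_1}$. So it acts on each fibre as a normal subgroup of $G_r$ containing a full cycle.

Call $r$ *cyclic* if $r=\lambda_1\circ X^d\circ\lambda_2$ with $\lambda_1,\lambda_2$ linear. Let $\operatorname{Aut}(h)$ be the group of linear $\lambda\in\bar{\mathbb Q}[X]$ with $h\circ\lambda=h$. The group $\Gamma_{z_0}$ fixes $z_j$ exactly when $z_j=\lambda(z_0)$ for some $\lambda\in\operatorname{Aut}(h)$. Consequently
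$$h\text{ has a cyclic right factor of degree }d\iff\sigma^{m/d}\text{ is central in }G_h.\tag{2.2}$$

A polynomial $r$ of degree $d\ge2$ is a *Chebyshev map for $\{c,c'\}$* if $r=\lambda_1\circ D_d(X,1)\circ\lambda_2$ with $\lambda_2\{c,c'\}=\{\pm2\}$. Its *target* is $\{b,b'\}=\lambda_1\{\pm2\}$. We use the following standard facts.

* For $d=2$ the condition says $r(c)=r(c')$.
* Such an $r$ has right factors of every degree dividing $d$. The nonlinear ones are Chebyshev maps for $\{c,c'\}$.
* If $r_1$ is a Chebyshev map for the target of $r$, then $r_1\circ r$ is one for $\{c,c'\}$.
* If $d\ge3$ we call $r$ *dihedral*. Then $r$ determines $\{c,c'\}$, and its critical values are $b,b'$. The group $G_r$ is dihedral, and its rotations are the elements fixing $\sqrt{(t-b)(t-b')}$.

### 2.3 Quoted theorems

**(R)** (Ritt's second theorem; see [ZM].) Let $a_1\circ u_1=a_2\circ u_2$, where $\deg a_1=\deg u_2>1$ and $\deg a_2=\deg u_1>1$ are coprime. Then $a_1,u_2$ are cyclic, or $a_2,u_1$ are cyclic, or all four are dihedral and $a_1,a_2$ have the same critical values.

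**(M)** (Müller [Mü95].) An indecomposable $r\in\mathbb Q[X]$ of degree $d$ is cyclic or dihedral of prime degree, or else $G_r$ is one of
$$\operatorname{Sym}(d)\ (d\ge4),\quad \operatorname{Alt}(d)\ (d\ge5\text{ odd}),\quad \mathrm{PGL}_2(5),\quad \mathrm{P\Gamma L}_2(8),\quad \mathrm{P\Gamma L}_2(9).$$
The last three act on the projective line, with $d=6,9,10$.

When $G_r$ is in the displayed list we call $r$ *large*, and we write $T$ for the socle of $G_r$. Thus $T=V_4$ if $d=4$, and otherwise $T$ is simple and 2-transitive. If $d$ is even, $G_r$ is 3-transitive. If $T=\mathrm{PSL}_2(q)$ with $q=5,9$, the $d$-cycles lie in $\mathrm{PGL}_2(q)\setminus T$. In all cases $\sigma^2\in T$; for $\mathrm{P\Gamma L}_2(8)$ this holds because $\tau$ inverts $\sigma$.

**(H)** ([Mo].) Let $q\in\{5,9\}$ and let $p$ be odd. The sum-zero vectors in $\mathbb F_p^{q+1}$, modulo the constant ones among them, form an irreducible $\mathrm{PSL}_2(q)$-module.

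**(GW)** (Grunwald–Wang [AT, Ch. X].) Suppose $c\in\mathbb Q^\times$ is an $n$th power in almost all $\mathbb Q_p$. Then $c\in\mathbb Q^{\times n}$, or $8\mid n$ and $c\in2^{n/2}\mathbb Q^{\times n}$.

### 2.4 Kronecker conjugacy

Polynomials $f,g\in\mathbb Q[X]$ are *Kronecker conjugate* if each $\alpha\in A$ fixes a root of $f$ exactly when it fixes a root of $g$. Every Davenport pair is Kronecker conjugate [Fr73]. Indeed, one specialises $t$ by Hilbert's irreducibility theorem and applies Chebotarev's theorem. The same argument applies if $f(\mathbb Q_p)=g(\mathbb Q_p)$ for almost all $p$.

The next lemma is known; compare [Fr73, Mü98].

**Lemma 2.1.** *Let $f,g$ be Kronecker conjugate, with $f$ monic of degree $n$.*

* *(a) $\deg g=n$ and $\Omega_f=\Omega_g$.*
* *(b) Every left factor of $f$ is Kronecker conjugate to a left factor of $g$ of the same degree.*
* *(c) The leading coefficient of $g$ satisfies the conclusion of (GW).*

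*Proof.* The element $\sigma^i$ fixes a root of $f$ exactly when $n\mid i$. So the degrees agree.

Let $N\lhd A$ be the kernel of the action on a block system for $f$. Its orbits are the blocks. Its orbits on the roots of $g$ also form a block system. An element $\alpha$ fixes an $N$-orbit exactly when some element of $\alpha N$ fixes a point of that orbit. This proves (b). Taking blocks of size one gives $\Omega_f=\Omega_g$.

Every multiplier fixes a root of $f$, hence a root of $g$. It therefore fixes an $n$th root of the leading coefficient of $g$. So (GW) applies. ∎

**Lemma 2.2.** *Let $q$ be odd and $a\in\mathbb F_q$. Then $D_8(X,a)$ and $D_8(\sqrt2X,a)$ take each value equally often on $\mathbb F_q$.*

*Proof.* We may assume that $2$ is a nonsquare, so $8\nmid q\pm1$. We must compare the values of $D_8(x,a)$ on the sets $x^q=\epsilon x$, for $\epsilon=\pm1$.

If $a\ne0$, write $x=\omega+a/\omega$. Each such $x$ arises exactly twice from the solutions of $\omega^{q-1}=\epsilon$ and the solutions of $\omega^{q+1}=\epsilon a$, listed separately. For either equation, multiplying $\omega$ by a suitable eighth root of unity changes $\epsilon$ and preserves $\omega^8$. If $a=0$, multiply $x$ itself by such a root. ∎

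This proves the "if" part of Theorem 1.1. We will prove the converse for all Kronecker conjugate pairs.

### 2.5 Kummer characters

Let $h$ be monic of degree $m$, and let $R\in\bar{\mathbb Q}(Z)^\times$. The action on $R(z_0)^{1/\ell}$ defines a character $[R]:\Gamma_{z_0}\to\mathbb Z/\ell$, and every character to $\mathbb Z/\ell$ arises in this way. Write $\deg R$ for the order of the pole of $R$ at infinity. Then $[R]$ takes the value $\deg R$ on every conjugate of $\sigma^m$.

We say that *$R$ is an $\ell$th power in $\Omega_h$* if $R(z_0)$ is one. Equivalently, $[R]$ is a character of $(G_h)_{z_0}$. We write $\equiv$ for equality modulo $\ell$th powers in $\bar{\mathbb Q}(Z)^\times$.

**Lemma 2.3.** *Let $R$ be an $\ell$th power in $\Omega_h$.*

* *(a) The divisor of $R$ modulo $\ell$ is invariant under $\operatorname{Aut}(h)$.*
* *(b) Let $h=h_1\circ r$, and let $S\lhd G_h$ have the fibres of $r$ as its orbits. If $[R]$ vanishes on $S_{z_0}$, then $R\equiv R_1\circ r$, where $[R_1]$ is a character of $(G_h)_{w_0}$ vanishing on $S$.*

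*Proof.* For (a), $\operatorname{Aut}(h)$ is induced by central elements of $G_h$. For (b), $(G_h)_{w_0}=S\,(G_h)_{z_0}$. ∎

When $R\equiv R_1\circ r$ for some $R_1$, we say that $R$ *descends along $r$*.

**Lemma 2.4.** *Let $r$ be a polynomial of degree $d\ge2$, and let $p$ be a prime. Let $\Sigma$ be the set of finite points where a rational function $R$ has order prime to $p$. Suppose that $R\circ r$ has order prime to $p$ at exactly two finite points $c,c'$.*

*Then $|\Sigma|\le2$. If $|\Sigma|=2$, as is the case when $p\mid\deg R$, then $p=2$ and $r$ is a Chebyshev map for $\{c,c'\}$ with target $\Sigma$.*

*Proof.* Put $s=|\Sigma|\ge1$. Then
$$sd-(d-1)\le|r^{-1}(\Sigma)|\le2+(sd-2)/p.$$
So $s\le2$. If $s=2$, then $p=2$ and $c,c'$ are unramified. After linear changes we have $r^2-4=(Z^2-4)U^2$ for a polynomial $U$. This Pell equation gives $r=\pm D_d(Z,1)$. ∎

## 3. Linked fibres

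Let $h=h_1\circ r\in\mathbb Q[X]$, with $r$ large of degree $d$. Let $N$ be the kernel of $r$, and let $S\le N$ consist of the elements acting through $T$ on every fibre. Since $\rho^2\in S$, the group $S$ induces $T$ on every fibre. Two fibres are *linked* if they are isomorphic as $N$-sets.

**Lemma 3.1.**

* *(a) $S=\prod_BT_B$, where $B$ runs over the linkage classes. The factor $T_B\cong T$ acts trivially outside $B$. If $d=4$, the $T_B$ are pairwise nonisomorphic simple $N$-modules.*
* *(b) Suppose each class has $e$ fibres. Then $\{z:N_z=N_{z_0}\}$ is the fibre of a cyclic right factor of degree $e$, and $\gcd(d,e)=1$.*
* *(c) Let $h'=h_1'\circ r'\in\mathbb Q[X]$, with $r'$ large of degree $d$. Suppose $\Omega_{h'}=\Omega_h$ and $r'$ has kernel $N$. Then each fibre of $r'$ is $N$-isomorphic to a fibre of $r$.*

*Proof.* Let $d\ge5$. Then $S$ is the last term of the derived series of $N$. Being a subdirect product of simple groups, it is a direct product of copies of $T$, and exactly one copy acts nontrivially on each fibre.

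Suppose the same copy acts on two fibres, of $r$ or of $r'$. The two actions have the same point stabilisers, because the subgroups of index $d$ in $T$ are conjugate. The one exception is $\operatorname{Alt}(6)$ with $d=6$. There the actions agree because $\rho^2$ has cycle type $(3,3)$ in both. The group $N$ acts on points as it acts on their stabilisers, so the fibres are $N$-isomorphic. This gives (a) and (c).

Let $d=4$. Then $N$ induces $\operatorname{Sym}(4)$ on each fibre, so $S=O_2(N)$. Each fibre gives a simple quotient $V_4$ of the semisimple $N$-module $S$. For (a) and (c) it suffices to show that fibres with isomorphic modules are $N$-isomorphic.

Translate so that $r=c_4Z^4+c_2Z^2+c_1Z+c_0$. Here $c_1\neq0$, as $r$ is indecomposable. For a fibre $\{z,z',z'',z'''\}$, consider the sums $z+z'$, $z+z''$, $z+z'''$. They generate the same field as the fibre, and up to sign they correspond to the nonzero elements of $V_4$. They are integral over $\bar{\mathbb Q}[t]$ and have product $-c_1/c_4$. So they have no finite zeros or poles.

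At a place of $\Omega_h$ over infinity the roots have simple poles, and a conjugate $\rho'$ of $\rho$ multiplies their leading coefficients by $\sqrt{-1}$. So two of the sums have simple poles there. The third, which corresponds to the element of $V_4$ fixed by $\rho'$, has a double zero. Thus the divisors of the sums depend only on the $N$-module. Fibres with isomorphic modules therefore have proportional sums and generate the same field. Hence they are $N$-isomorphic.

For (b), the set in question is a block meeting each fibre of one class exactly once. Blocks through $z_0$ are subgroups of $\mathbb Z/m$, so $\gcd(d,e)=1$. If $e>1$, apply (R) to the right factor of degree $de$. ∎

Now let $h=h_1\circ r$ with $r$ dihedral, possibly decomposable, with critical values $b,b'$. Let $\eta_j$ be the quadratic character of $\Gamma_{w_j}$ given by $\sqrt{(w_j-b)(w_j-b')}$. Each conjugate $\rho'$ of $\rho$ acts on the fibre over $w_j$ as $\rho^{s_j(\rho')}$, where $s_j(\rho')=\pm1$. We have
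$$s_j(\alpha\rho'\alpha^{-1})=(-1)^{\eta_j(\alpha)}s_j(\rho')\qquad(\alpha\in\Gamma_{w_j}).\tag{3.1}$$
In this setting the fibres over $w_i$ and $w_j$ are *linked* if $s_i=s_j$.

**Lemma 3.2.**

* *(a) The linkage classes are the fibres of a right factor $r_1$ of $h_1$. It is linear or a Chebyshev map for $\{b,b'\}$, so $r_1\circ r$ is dihedral.*
* *(b) Let $r'$ be dihedral of the same degree as $r$, with $\Omega_{h_1\circ r'}=\Omega_h$ and with signs $s_j'$. Suppose $s_0'=s_\delta$, where $2\delta=0$ in $\mathbb Z/\deg h_1$. Then $r$ and $\lambda\circ r'$ have the same critical values, for some $\lambda\in\operatorname{Aut}(h_1)$ of order at most $2$.*

*Proof.* (a) The group $\Gamma$ permutes the $s_j$ up to sign, and $s_j(\rho)=1$ for all $j$. So the classes are blocks. The stabiliser of the class of $w_0$ acts on $s_0$ by a quadratic character. This character extends $\eta_0$ and vanishes on powers of $\sigma$. Apply Lemma 2.4.

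(b) Conjugating by $\sigma$ gives $s_j'=s_{j+\delta}$, so $r$ and $r'$ have the same $r_1$. If $\deg r_1\ge3$, then $r_1$ determines both pairs of critical values. If $s_\delta=s_0$, which holds when $\deg r_1=2$, use (3.1). In the remaining case $r_1$ is linear. Then $\Gamma_{w_0}$ preserves $\pm s_\delta$, so it fixes $w_\delta$. Hence $w_\delta=\lambda(w_0)$ for an involution $\lambda\in\operatorname{Aut}(h_1)$, and (3.1) applies again. ∎

## 4. Radicals in the splitting field of a polynomial

In this section $h\in\mathbb Q[X]$ is monic of degree $m$.

**Lemma 4.1.** *Let $r$ be a noncyclic indecomposable right factor of $h$, of degree $d$. Let $\ell=2$, or let $\ell=4$ and $d$ be odd. Then every $R$ that is an $\ell$th power in $\Omega_h$ descends along $r$. If $r$ is large, $[R_1]$ can be taken to vanish on $S$.*

*Proof.* We use Lemma 2.3(b). If $r$ is dihedral, the conjugates of $\rho$ generate a group of odd order, which serves as $S$.

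Let $r$ be large, and let $B$ be the class containing $z_0$. If $d=4$, then $S_{z_0}=\prod_{B'\ne B}T_{B'}$. The restriction of $[R]$ to this group is invariant under $SN_{z_0}=N$, so it vanishes.

If $d\ge5$, then $[R]$ vanishes on the perfect groups $T_{B'}$ for $B'\ne B$. The point stabiliser in $T_B$ has a quotient of order $2$ only if $T=\mathrm{PSL}_2(q)$ with $q=5,9$. In that case $\ell=2$. Choose $\alpha\in N_{z_0}$ acting on the fibre as a generator of a split torus of $\mathrm{PGL}_2(q)$. Then $\alpha^2\in S$, and its $T_B$-component generates the abelianisation of the point stabiliser. Finally $[R](\alpha^2)=0$. ∎

**Proposition 4.2.** *Let $c\ne c'$, and let $R=(Z-c)(Z-c')$ be a square in $\Omega_h$. Suppose that no right factor of $h$ is a Chebyshev map for $\{c,c'\}$.*

* *(a) We have $h=h_1\circ r$ with $r$ large of even degree $d$, and no two fibres are linked. Moreover $R\equiv r-b$ for some $b$, and the quadratic character $\eta'$ of $\sqrt{w_0-b}$ vanishes on $S$.*
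* *(b) If $R$ is real, some $\alpha\in\tau\Gamma$ fixes exactly one or two roots $z_j$ and negates $\sqrt{R(z_j)}$ for each of them.*

*Proof.* (a) Clearly $m>1$. By Lemma 2.3(a), a nontrivial element of $\operatorname{Aut}(h)$ would interchange $c$ and $c'$. It would give a quadratic right factor that is a Chebyshev map for $\{c,c'\}$. So $\operatorname{Aut}(h)=1$.

Let $r$ be an indecomposable right factor. By Lemma 4.1, $R\equiv R_1\circ r$. By Lemma 2.4 and the hypothesis, $R_1$ has odd order at exactly one finite point $b$. So $R\equiv r-b$. Hence $d$ is even and $r$ is large. By Lemma 3.1(b), no two fibres are linked.

(b) We have $r-b=RU^2$, with $b$ and $U$ real. Put $\tau'=\tau\rho$. It fixes $w_0$, negates $\sqrt{w_0-b}$, and acts over $w_0$ as an involution without fixed points. If $\deg h_1$ is even, it fixes one further root $w_*$ of $h_1$ and two points over it. It fixes no other root of $h_1$. It suffices to multiply $\tau'$ by an element of $N\cap\ker\eta'$ so as to obtain one or two fixed points over $w_0$ and none over $w_*$.

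Let $d\ge6$. We can modify the two fibres independently by elements of $T$. The average number of fixed points on a coset of a transitive group is $1$. So over $w_*$ the coset $\tau'T$ contains an element without fixed points. Over $w_0$, either coset of $\operatorname{Alt}(d)$ contains an element with exactly one fixed point. If instead $T=\mathrm{PSL}_2(q)$, then $\tau'$ inverts $\rho$ and so lies in $\mathrm{PGL}_2(q)$. Choose a nonidentity element of $\tau'T$ with a fixed point. It has at most two.

Let $d=4$. Multiply $\tau'$ by a 3-element of $N$ acting nontrivially over $w_0$. The product is a 3-cycle over $w_0$ and is odd over $w_*$. Using the factor $V_4$ at $w_*$, turn it into a 4-cycle there. ∎

**Lemma 4.3.** *Let $p$ be an odd prime, and let $r$ be a noncyclic indecomposable right factor of $h$, of degree $d$.*

* *(a) If $R_1(w_0)$ is a $p$th power in $\Omega_h$, then $p\mid\deg R_1$.*
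* *(b) If $R$ is real and is a $p$th power in $\Omega_h$, then $R$ descends along $r$.*

*Proof.* In (a), $[R_1]$ takes the value $\deg R_1$ on all conjugates of $\rho$. In (b), conjugation by $\tau$ negates $[R]$.

Let $r$ be large. Then (a) holds because $\rho^2\in S$ and $S$ has no quotient of order $p$. The group $S_{z_0}$ can have such a quotient only if $T$ is $\operatorname{Alt}(5)$ or $\mathrm{PSL}_2(8)$. In these cases $\tau$ acts on the fibre as an element of $T$ fixing $z_0$. It therefore induces an inner automorphism of the point stabiliser in $T_B$. So $[R]$ vanishes on $S_{z_0}$, and (b) follows.

Let $r$ be dihedral, and let $V$ be the elementary abelian $d$-group generated by the conjugates of $\rho$. Both claims are immediate if $d\ne p$. For $d=p$ it suffices to show:

1. $V$ has no nonzero $\Gamma$-invariant linear functional;
2. $V_{z_0}$ has no nonzero $\Gamma_{z_0}$-invariant linear functional that is negated by $\tau$.

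Write $h=h_0\circ\tilde r$, where $\tilde r$ is a dihedral right factor of maximal degree divisible by $p$. Let $\tilde w_j$ be the roots of $h_0$. Then $V\subset E=\bigoplus_jL_j$, where $L_j\cong\mathbb F_p$ is the group of rotations of order dividing $p$ of the fibre over $\tilde w_j$. The group $\Gamma_{\tilde w_j}$ acts on $L_j$ by $(-1)^{\eta_j}$. The subspace $V_{z_0}$ is defined by the vanishing of the $L_0$-coordinate. Since $\sigma^{\deg h_0}$ acts trivially on $E$, invariance under $\Gamma_{z_0}$ is the same as invariance under $\Gamma_{\tilde w_0}$.

If $\eta_0$ is nontrivial on the kernel of $\tilde r$, then this kernel has no trivial composition factor in $E$. Both claims follow.

Otherwise Proposition 4.2(a) applies to $h_0$ and the critical values of $\tilde r$. It gives a large right factor $r_0$ of $h_0$ of even degree $d_0$, a group $S=\prod_iT_i\le G_{h_0}$ with one factor for each fibre, and a character $\eta'$.

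Let $E_i\subset E$ be the summand belonging to the $i$th fibre of $r_0$. It is the permutation module twisted by the conjugate of $(-1)^{\eta'}$ at that fibre. Choose a corresponding basis $e_j$, $j\in\mathbb Z/d_0$, numbered along $\rho_0=\sigma^{(\deg h_0)/d_0}$. The element $\rho_0$ centralises $\rho$, and $\eta'(\rho_0)=1$. So the component $v_i$ of $\rho$ in $E_i$ is a nonzero multiple of $\sum(-1)^je_j$. Hence $V\subset\bigoplus E_i^0$, where $E_i^0$ is the sum-zero subspace.

The group $T_i$ is transitive and has no quotient of order $p$. So a function on the fibre that is $T_i$-invariant modulo constants is constant. This has two consequences. First, $E_i^0$ has no nonzero $T_i$-invariant functional. Second, $(\alpha-1)v_i\in V\cap E_i^0$ is nonconstant for some $\alpha\in T_i$.

It follows that $V\supset E_i^0$. For $\operatorname{Sym}(d_0)$ apply a transposition; otherwise use (H) and the first consequence. Thus $V=\bigoplus E_i^0$, which proves claim 1.

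A functional as in claim 2 vanishes on $E_i^0$ for every fibre not containing $\tilde w_0$. On the remaining fibre, number the basis so that $e_0$ spans $L_0$. Since $\tau$ inverts $\rho$, we have $\tau e_j=-e_{-j}$. So $\tau$ fixes $e_1-e_{-1}$, and the functional vanishes on this vector. By 3-transitivity it vanishes on all $e_j-e_{j'}$ with $j,j'\neq0$. Hence it is zero. ∎

**Corollary 4.4.** *If $p$ is an odd prime and $c\ne c'$ are real, then $(Z-c)/(Z-c')$ is not a $p$th power in $\Omega_h$.*

*Proof.* Suppose it is. Then $m>1$. Its divisor modulo $p$ is invariant under no nontrivial linear map, so $\operatorname{Aut}(h)=1$. By Lemma 4.3 it descends, along an indecomposable right factor, to a function of degree divisible by $p$. This contradicts Lemma 2.4. ∎

Let $\ell$ be a prime or $4$, and let $f=h\circ(X^\ell+c)$ with $c\in\mathbb Q$. Let $K\le G_f$ be the kernel of $X^\ell+c$. Let $\chi_j:K\to\mathbb Z/\ell$ be the Kummer character of $z_j-c$. The relation $\chi_i=\chi_j$ defines a block system for $h$. So if the $\chi_j$ are not pairwise distinct, they are constant on the fibres of some indecomposable right factor $r$ of $h$.

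**Lemma 4.5.** *For such an $r$, of degree $d$, one of the following holds:*

1. *$\gcd(d,\ell)=1$ and $f$ has a right factor of degree $d$;*
2. *$r$ is cyclic with critical point $c$, so $f$ has a cyclic right factor of degree $d\ell$;*
3. *$d=\ell=2$.*

*Proof.* Suppose $r$ is cyclic, with critical point $0$ after a translation. Then $(\zeta_dZ-c)/(Z-c)$ is an $\ell$th power in $\Omega_h$. By Lemma 2.3(a), the divisor $(c)-2(\zeta_dc)+(\zeta_d^2c)$ vanishes modulo $\ell$. This gives alternative 2 or 3.

Suppose $r$ is not cyclic. Summing the $\chi_j$ over a fibre shows that
$$R=\frac{r(Z)-r(c)}{(Z-c)^d}$$
is an $\ell$th power in $\Omega_h$. If $\gcd(d,\ell)=1$, then $R$ descends by Lemma 4.1 or 4.3(b). Hence $Z-c\equiv R_1\circ r$ for some $R_1$. The field generated by a root of $f$ over $z_0$ then contains $\bar{\mathbb Q}(w_0,R_1(w_0)^{1/\ell})$ with index $d$. This gives alternative 1. If $\ell$ is odd and divides $d$, we contradict Lemma 4.3(a).

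It remains to exclude a large $r$ of even degree when $\ell$ is even. Passing to $h\circ(X^2+c)$, we may assume $\ell=2$. Let $H$ be the group induced by $\Gamma_{w_0}$ on the $2d$ roots of $f$ over $w_0$. Let $M\lhd H$ be its subgroup of sign changes.

A multiplier congruent to $1+d$ modulo $2d$ normalises $H$. By (2.1) it acts as the sign change $(+,-,+,-,\dots)$. Its commutators with $H$ lie in $M$. Since $G_r$ is primitive, one of them is a nonconstant sign vector.

Let $L\lhd H$ be the image of the kernel of $r\circ(X^2+c)$. By hypothesis $K$ maps onto $\{\pm1\}$. So $L/\{\pm1\}$ is a quotient of the kernel $N\le G_h$ of $r$. Also $[M,L]\subset M\cap L$.

Let $d\ge6$. The image of $S$ in $L/\{\pm1\}$ is a normal product of nonabelian simple groups, so it centralises $(M\cap L)/\{\pm1\}$. Thus $T$ acts trivially on each factor of $M\supset M\cap L\supset\{\pm1\}\supset1$. Being perfect, it acts trivially on $M$. This is impossible, as $M$ contains a nonconstant vector.

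Let $d=4$. Then $M$ contains the group $M_0$ of even sign changes, and $L\supset[M_0,L]=M_0$. So $L/\{\pm1\}$ has two isomorphic chief factors, $M_0/\{\pm1\}$ and $V_4$. But $N/S$ embeds in a power of $\operatorname{Sym}(3)$. So the noncyclic chief factors of $N$ are the $T_B$, and these are pairwise nonisomorphic by Lemma 3.1. ∎

## 5. A lemma on value sets

**Lemma 5.1.** *Let $p$ be an odd prime and $F$ a cyclic group of order $p^k$ or $2p^k$. Let $C$ be a translation-invariant space of functions $F\to\mathbb F_p$ that contains the constants. Let $\Phi$ be a linear automorphism of $C$ that commutes with translations and with $\operatorname{Aut}(F)$, and that preserves the value set of every function.*

*Then there is a translation $\varepsilon$, with $\varepsilon^2=1$, such that $\nu=\varepsilon\Phi-1$ has the following properties.*

* *(a) $\nu^2=0$, and $\nu$ kills every nonsurjective function in $C$.*
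* *(b) Either $\nu=0$, or $k\ge1$ and $(\gamma-1)^2C=(\gamma-1)\nu C=0$, where $\gamma$ is a translation of order $p$.*

*Proof.* Let $x=1+Y$ be translation by $1$ on functions on $\mathbb Z/p^k$. Say that a function has *degree $<l$* if $Y^l$ kills it. These functions are spanned by the functions $i\mapsto\binom ij$ with $j<l$. The spaces so obtained are the only translation-invariant subspaces.

Write a function on $F$ as a pair $(P_+,P_-)$ of functions on $\mathbb Z/p^k$, with values $P_+\pm P_-$. If $|F|$ is odd, take $P_-=0$. Then $C$ is defined by conditions $\deg P_\pm<d_\pm$. The map $\Phi$ acts on the two components by series $\phi_\pm(Y)$ modulo $Y^{d_\pm}$. These series are invariant under $x\mapsto x^\mu$ for all $\mu\in\mathbb Z_p^\times$. Applying $\Phi$ to constant components gives $\phi_+(0)=1$ and, if $d_->0$, $\phi_-(0)=\pm1$. Choose $\varepsilon$ so that the series $\nu_\pm$ describing $\nu$ have no constant term.

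*Claim.* If $\psi\in\mathbb F_p[[Y]]$ has valuation $l\ge1$ and is invariant modulo $Y^{2l}$, then $l=(p-1)p^j$ for some $j$.

The leading coefficient shows that $p-1$ divides $l$. The substitution $\mu=1+p$ is $Y\mapsto Y+Y^p+Y^{p+1}$. If $p\nmid l$, it changes $\psi$ by a series of valuation exactly $l+p-1$. This forces $l=p-1$.

If $l=pl'$, then $l'\ge2$. Write $\psi=\sum_{i=0}^{p-1}x^i\psi_i(x^p)$. The least valuation of the $\psi_i$ is $l'$. Invariance gives $x^i\psi_i(x^{1+p})=\psi_i(x)$ modulo $Y^{2l'}$. For $i\ne0$, the difference of the two sides has valuation one more than that of $\psi_i$. So these $\psi_i$ have valuation at least $2l'-1>l'$. Therefore $\psi_0$ has valuation $l'$, and it is invariant modulo $Y^{2l'}$. The claim follows by induction.

(a) Suppose $\nu_\pm^2\ne0$ on its component. Then $\nu_\pm$ has valuation $l=(p-1)p^j$. By Lucas' theorem, $P(i)=2\binom il-1$ has value set $\{\pm1\}$. On that component $\varepsilon\Phi$ adds a nonzero constant to $P$, which changes the value set. So $\nu^2=0$.

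For any $\varphi\in C$, the functions $(\varepsilon\Phi)^i\varphi=\varphi+i\nu\varphi$ all have the same value set. If $\nu\varphi\ne0$, that set is $\mathbb F_p$.

(b) Suppose $\nu\ne0$. Then $D=\max d_\pm\ge2$. Choose a power $q$ of $p$ with $q<D\le pq$. Write $i$ modulo $pq$ as $i_0+qi_1$, with $0\le i_0<q$. For $e\le p$, the functions of degree $<eq$ are the polynomials in $i_1$ of degree $<e$ whose coefficients are arbitrary functions of $i_0$.

Let $C_0$ be the span of the nowhere vanishing functions in $C$. It is killed by $\nu$. It is translation-invariant, so with any pair it contains both components. A pair vanishes nowhere exactly when $P_+(i)\ne\pm P_-(i)$ for all $i$. This condition is symmetric in the two components, so in describing $C_0$ we may assume $d_+=D$.

The space $C_0$ contains every element of $C$ of degree $<q$. Indeed, the nowhere vanishing functions of $i_0$ span all functions of $i_0$. Also, for any $P_-(i_0)$ one can choose $P_+(i_0)$ avoiding $\pm P_-(i_0)$.

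Suppose $D>2q$. We show that every component $P$ lies in $C_0$, by induction on its degree $e\ge1$ in $i_1$. By induction we may alter the lower coefficients freely.

* If $e\ge2$, alter them so that for each $i_0$ the polynomial has no zero in $\mathbb F_p$.
* If $P=c_1i_1$ is in the plus component, it is a difference of two quadratics without zeros, up to lower terms.
* If $P=c_1i_1$ is in the minus component, use the pair $(i_1^2+c_0,P)$, with $c_1^2-4c_0$ a nonsquare for each $i_0$.

Thus $C_0=C$, contrary to $\nu\ne0$.

So $D\le2q$, and $Y^{2q}C=0$. Since $\nu$ kills the elements of degree $<q$, we get $Y^q\nu C=0$. Finally $q\le p^{k-1}$, so $Y^q$ divides $\gamma-1$. ∎

## 6. Kronecker conjugate polynomials are geometrically equivalent

We prove by induction on $n$ that Kronecker conjugate $f,g$ of degree $n$ satisfy alternative 1 or 2 of Theorem 1.1. We may assume that $n>1$ and that $f$ is monic. Put $G=G_f=G_g$.

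**Proposition 6.1.** *Under the induction hypothesis, $g=f\circ\lambda$ for a linear $\lambda\in\bar{\mathbb Q}[X]$.*

Let $f=h\circ u$, with $\deg u>1$ and $m=\deg h$. By Lemma 2.1(b) and induction, $g=h\circ v$ with $v\in\mathbb Q(\sqrt2)[X]$.

If $\deg u$ is even, we can take $v\in\mathbb Q[X]$. Indeed, Lemma 2.1(c) shows that the degree-$m$ left factor of $g$ has leading coefficient in $\mathbb Q^{\times m}$. In alternative 2 this coefficient would lie in $2^{m/2}\mathbb Q^{\times m}$.

If $u,v$ are cyclic with critical values $c,c'$, it is enough to prove that $c'\in\operatorname{Aut}(h)c$.

### 6.1 Two indecomposable right factors

Suppose $f$ has indecomposable right factors $u_1,u_2$ of different, hence coprime, degrees. Write $f=h\circ U$, where $U=a_1\circ u_1=a_2\circ u_2$ has degree $\deg u_1\deg u_2$. By induction $g=h\circ a_1\circ v_1=h\circ a_2\circ v_2$ with $v_1,v_2$ real. Thus $U'=a_1\circ v_1$ equals $\lambda\circ a_2\circ v_2$ for a real $\lambda\in\operatorname{Aut}(h)$. After a translation, $\lambda=\pm X$.

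The left factors $a_1,a_2$ have coprime degrees, so they determine $U$ up to a linear substitution. This settles the case $\lambda=X$.

If $\lambda=-X$, then $h$ is even. It suffices to show that for some $i$ the polynomials $-a_i$ and $a_i$ differ by a linear substitution. For then one of $\pm U'$ has both $a_1$ and $a_2$ as left factors.

If neither $a_i$ is cyclic, (R) shows that $a_1,a_2,-a_2$ are dihedral with the same critical values. These values are therefore $\pm\beta$ for some $\beta$, and an $a_i$ of odd degree has the required property.

Otherwise, say $a_1$ is cyclic with critical value $\beta$. If $\beta=0$, we are done. If not, let $p$ be a prime dividing $\deg a_1$. The curves $Y^p=\pm a_2(X)-\beta$ have genus zero and are ramified over $X=\infty$. So each has exactly one finite branch point. Apply Lemma 2.4 with $R=(W-\beta)/(W+\beta)$ and $r=a_2$. It shows that $p=2$ and that $a_2$ is dihedral with critical values $\pm\beta$. Its degree is odd, so we are done.

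**From now on $u$ is the only indecomposable right factor of $f$.** Let $K=\operatorname{Gal}(\Omega_f/\Omega_h)$ be the common kernel of $u$ and $v$.

### 6.2 The factor $u$ is large

The factor $u$ is large exactly when $K$ is nonsolvable or $\deg u=4$. So in this case the corresponding factor of $g$ is large too. By Lemma 3.1(c), there are roots $x$ of $f$ and $y$ of $g$ with $K_x=K_y$. By Lemma 3.1(b) and the uniqueness of $u$, this equation determines $x$ from $y$. Hence $\Gamma_y=\Gamma_x$, and $x$ is a linear polynomial in $y$.

### 6.3 The factor $u$ is cyclic or dihedral of odd prime degree $p$

By (2.2), $v$ has the same type as $u$. Using Lemma 2.1(c), rescale the variable of $g$ over $\mathbb Q(\sqrt2)$ so that $v$ is monic. The Kronecker condition persists for elements fixing $\sqrt2$, and we use only such elements.

Let $P$ be the normal Sylow $p$-subgroup of $K$. Let $x_j,y_j$ be the roots of $f,g$. Define $\chi_j,\chi_j':P\to\mathbb F_p$, for $j\in\mathbb Z/m$, by
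$$\kappa x_j=x_{j+m\chi_j(\kappa)},\qquad\kappa y_j=y_{j+m\chi_j'(\kappa)}.$$
All these characters take the value $1$ on $\sigma^m$. In the cyclic case they are the Kummer characters of §4.

Let $\mu$ be a multiplier with $p$-component $1$. The indices of the $z_j$ fixed by $\mu$ form a subgroup $F$ of order $p^k$ or $2p^k$. By (2.1), $\mu$ fixes every root of $f$ and of $g$ over these $z_j$. Apply the Kronecker condition to the elements $\mu\kappa\sigma^{im}$. It shows that, for every $\kappa\in P$, the functions $\chi(\kappa)|_F$ and $\chi'(\kappa)|_F$ have the same value set.

In particular $\Phi:\chi(\kappa)|_F\mapsto\chi'(\kappa)|_F$ is a well-defined isomorphism. By (2.1), it commutes with translations and with $\operatorname{Aut}(F)$. Isomorphic ideals of $\mathbb F_p[F]$ are equal, and they are principal. So $\Phi$ is an automorphism of a space $C$, and it is multiplication by some $\phi\in\mathbb F_p[F]$. Lemma 5.1 applies and gives $\varepsilon$ and $\nu$.

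Let $\mathbb Z/m$ act on $P$ through conjugation by $\sigma$. By translation, $\chi_j'=\chi_j\circ\phi$ for all $j$. Likewise, an element of $\mathbb F_p[F]$ that kills $C$ kills $P$.

**The dihedral case.** On conjugates of $\sigma^m$ we have $\chi_j=s_j=\pm1$. Lemma 5.1(a) gives $s_0'=s_\delta$ with $2\delta=0$. By Lemma 3.2(b), $u$ and $\lambda\circ v$ have the same critical values for some $\lambda\in\operatorname{Aut}(h)$. Dihedral polynomials of the same odd degree with the same critical values differ by a linear substitution. So we are done.

**The cyclic case.** After translations, $u=X^p+c$ and $v=X^p+c'$, with $c,c'$ real. Here $P=K$.

Suppose the $\chi_j$ are not pairwise distinct. Lemma 4.5 and the uniqueness of $u$ give a cyclic right factor of $f$ of degree $p^2$. By (2.2), $g$ has one too. Then $c$ and $c'$ both equal the critical point of the degree-$p$ right factor of $h$, and we are done.

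So assume the $\chi_j$ are pairwise distinct. Then $G_h$ acts faithfully on $K$. Both $\chi$ and $\chi'$ are $G$-equivariant, so $\phi$ commutes with $G$ on $K$. Hence so does $\phi^p=\varepsilon$. If $\varepsilon\ne1$, then by (2.2) $h$ is even after a translation. Replacing $v(X)$ by $-v(-X)$ replaces $\phi$ by $\varepsilon\phi$. So we may assume $\phi=1+\nu$.

If $\nu=0$, then $R=(Z-c)/(Z-c')$ is a $p$th power in $\Omega_h$. Corollary 4.4 gives $c=c'$.

Suppose $\nu\ne0$, and put $\gamma=\sigma^{m/p}$. By Lemma 5.1(b),
$$\chi_0-2\chi_{m/p}+\chi_{2m/p}=0,\tag{6.1}$$
and $\gamma$ acts trivially on the $G$-module $\nu K$. So $\chi_j'-\chi_j$ is constant on each orbit of the normal closure of $\gamma$ in $G_h$. Choose an indecomposable right factor $r$ of $h$, of degree $d$, whose fibres lie inside these orbits.

Suppose $r$ is cyclic, with critical point $0$ after a translation. Then $R(\zeta_dZ)/R(Z)$ is a $p$th power in $\Omega_h$. Lemma 2.3(a) gives
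$$(c)-2(\zeta_dc)+(\zeta_d^2c)=(c')-2(\zeta_dc')+(\zeta_d^2c')\pmod p .$$
The left side vanishes only if $c=0$, and the right side only if $c'=0$. So $c'\in\langle\zeta_d\rangle c$, and we are done.

Suppose $r$ is not cyclic. We derive a contradiction. If $p\mid d$, then (6.1) implies that the $\chi_j$ sum to zero on each fibre, because $(\gamma-1)^{p-1}=\sum_{i<p}\gamma^i$. So $w_0-r(c)$ is a $p$th power in $\Omega_h$, contrary to Lemma 4.3(a). Thus $p\nmid d$.

If $p$ divided the number of fibres in a linkage class, then $h$ would have a right factor of degree $p$, by Lemma 3.1(b) or 3.2(a). Its fibres would be the orbits of the normal closure of $\gamma$, which forces $d=p$. So $z_0,z_{m/p},z_{2m/p}$ lie in three different classes.

If $r$ is large, apply to (6.1) the factor $T_B$ belonging to the class of $z_0$. This shows that $\chi_j$ is constant on the fibre of $z_0$.

If $r$ is dihedral, let $V$ be the $d$-group generated by the conjugates of $\rho$. It acts on the three fibres through three different quotients of order $d$. Decompose (6.1) into eigenvectors for $V$ over $\bar{\mathbb F}_p$. This shows that $V$ fixes $\chi_0$, so again $\chi_j$ is constant on the fibre of $z_0$. In both cases this contradicts the distinctness of the $\chi_j$.

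### 6.4 The factor $u$ is quadratic

Write $u=X^2+c$ and $v=bX^2+c'$, with $b,c,c'\in\mathbb Q$. If $\alpha\in A$ fixes $z_j$, let $\chi_j(\alpha)\in\mathbb F_2$ record whether it interchanges the two roots of $f$ over $z_j$. Define $\chi_j'$ in the same way for $g$. Apply the Kronecker condition to $\alpha$ and $\alpha\sigma^m$. It shows that $\chi(\alpha)$ and $\chi'(\alpha)$ have the same value set on the fixed points of $\alpha$.

Let $B\le\mathbb Z/m$ consist of the $j$ such that $\sigma^j$ centralises $K$. The condition $j\in B$ is equivalent to $\chi_j=\chi_0$ on $K$, and also to $\chi_j'=\chi_0'$ on $K$.

*Claim.* If $|B|\le2$, then $\chi_0'=\chi_\delta$ on $K$, where $\delta=0$ or $\delta=m/(2|B|)$.

Take a multiplier $\mu$ with 2-component $1+2|B|$. Its fixed set is $F=\{j:2|B|j=0\}$, which contains $B$ with index at most $2$. By (2.1), $\chi_j(\mu)$ is $0$ on $B$ and $1$ on $F\setminus B$. If $F=B$, then $\chi_0'(\mu\kappa)=\chi_0(\kappa)$ for all $\kappa\in K$. Otherwise put $\delta=m/(2|B|)$. The same equality then holds whenever $\chi_0(\kappa)\ne\chi_\delta(\kappa)$. So $\chi_0'+\chi_0$ is $0$ or $\chi_0+\chi_\delta$ on $K$. This proves the claim.

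**The case $|B|=1$.** If $\delta=m/2$, then $\Gamma_{z_0}$ fixes $z_\delta$. So $z_\delta=\lambda(z_0)$ for a rational involution $\lambda\in\operatorname{Aut}(h)$, and we replace $v$ by $\lambda\circ v$. Thus we may assume $\chi'=\chi$ on $K$. Then $R=(Z-c)(Z-c')$ is a square in $\Omega_h$. We may assume $c\ne c'$.

Suppose some right factor $r$ of $h$ is a Chebyshev map for $\{c,c'\}$. We may take its degree $d$ to be prime. If $d=2$, then $c'\in\operatorname{Aut}(h)c$. If $d$ is odd, then $r\circ u$ is dihedral of degree $2d$, contrary to the uniqueness of $u$.

Suppose there is no such factor. Let $\alpha=\tau$ if $b<0$, and take $\alpha$ from Proposition 4.2(b) if $b>0$. Then $\alpha$ fixes one or two $z_j$, and $\chi_j'(\alpha)=\chi_j(\alpha)+1$ for each of them. Two distinct $\chi_j$ are linearly independent on $K$. So after multiplying $\alpha$ by an element of $K$, we have $\chi_j(\alpha)=0$ and $\chi_j'(\alpha)=1$ at every fixed point. This contradicts Kronecker conjugacy.

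**The case $|B|>1$.** By Lemma 4.5, after a translation we have $h=h_1(Z^2)$ and $m/2\in B$. By (2.2), $c=0$ if and only if $c'=0$. Assume both are nonzero. Then $u^2$ and $v^2$ are dihedral quartics, with critical values $\{0,c^2\}$ and $\{0,c'^2\}$.

Let $\rho'$ be a conjugate of $\rho=\sigma^{m/2}$. Then $\rho'\rho^{-1}\in K$, and
$$s_j(\rho')=(-1)^{\chi_j(\rho'\rho^{-1})}.\tag{6.2}$$
The same formula holds for $s_j'$ and $\chi_j'$.

If $|B|>2$, then (6.2) and Lemma 3.2(a) show that the right factor of $h_1$ of degree $|B|/2$ is a Chebyshev map for both pairs. Hence $c^2=c'^2$.

If $|B|=2$, the claim and Lemma 3.2(b) give $\lambda\{0,c'^2\}=\{0,c^2\}$, for some $\lambda\in\operatorname{Aut}(h_1)$ of order at most $2$. Then either $c'^2=c^2$, or $\lambda=-X$ and $c'^2=-c^2$. In the second case $h\in\mathbb Q[Z^4]$.

In every case $c'\in\operatorname{Aut}(h)c$. This proves Proposition 6.1. ∎

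## 7. Quadratic twists

An even monic polynomial over $\mathbb Q$ that is cyclic or dihedral equals $D_d(X,a)$ plus a constant, with $a\in\mathbb Q$. It is cyclic exactly when $a=0$, provided $d\geq 4$.

**Proposition 7.1.** *Let $f\in\mathbb Q[X]$ be monic and even, and let $b\in\{-1,2,-2\}$. Suppose that $f(X)$ and $f(\sqrt b\,X)$ are Kronecker conjugate. Put $\ell=4$ if $b=-1$, and $\ell=8$ otherwise.*

*Then $f$ has a cyclic or dihedral right factor of degree $\ell$. If $b<0$, this factor is cyclic.*

*Proof.* We use induction on $n=\deg f$. The hypothesis gives:

$(\dagger)$ *an element of $A$ that moves $\sqrt b$ fixes some root of $f$ if and only if it negates some root of $f$.*

In Steps 1 and 2, $\mu$ is a multiplier with 2-component $1+\ell/2$. It moves $\sqrt b$ and fixes $x_0$. Since $-x_j=x_{j+n/2}$, condition $(\dagger)$ gives $\ell\mid n$.

**Step 1. Suppose $f=h\circ u$ with $u$ indecomposable of odd degree.** We may take $u$ odd and $h$ even. By Lemma 2.1(b), the induction hypothesis applies to $h$. Put $m=\deg h$ and $\mu'=\sigma^{n/2}\mu$. For $\kappa\in G_f$, the element $\mu\kappa$ negates a root exactly when $\mu'\kappa$ fixes it.

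*Let $u$ be large*, with $e$ fibres in each linkage class. By Lemma 3.1(b), $\sigma^{n/e}$ is central, and it suffices to show that $\ell\mid e$. Suppose not. The $z_j$ fixed by $\mu'$ are those with $j$ an odd multiple of $m/\ell$. None of them is in the class of $z_0$. Any two in the same class are related by a power of $\sigma^{n/\gcd(e,\ell/2)}$, which commutes with both $\mu'$ and $G_f$.

Every coset of the 2-transitive group $T$ contains an element without fixed points. Indeed, the average number of fixed points is $1$, and some element has at least two. So we can choose $\kappa\in S$, trivial on the class of $z_0$, such that $\mu'\kappa$ fixes no root. But $\mu\kappa$ fixes $x_0$, contrary to $(\dagger)$.

*Let $u$ be cyclic or dihedral of degree $p$.* Take the $p$-component of $\mu$ to be $1$, and define $P$ and $\chi_j$ as in §6.3. The fixed set $F$ of $\mu$ in $\mathbb Z/m$ is a subgroup of order $p^k\ell/2$. The fixed set of $\mu'$ is $F+m/\ell$. Each of $\mu,\mu'$ fixes all roots of $f$ over its fixed set. By $(\dagger)$, $\chi(\kappa)$ has the same value set on $F$ as on $F+m/\ell$.

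Hence $\chi_{m/\ell}$ is a linear combination of the $\chi_j$ with $j\in F$. So translation by $m/\ell$ acts on $P$ as an element of $\mathbb F_p[F]$. Raise this identity to the power $p^{2k}$, which is $1$ modulo $8$. We may then replace $F$ by its subgroup of order $\ell/2$. Moreover $\chi_{j+m/2}=\chi_j$, because $\sigma^{n/2}$ is central. Evaluating at $\sigma^m$, we obtain
$$\chi_{m/\ell}=\beta\chi_0+(1-\beta)\chi_{2m/\ell}\qquad\text{for some }\beta\in\mathbb F_p.\tag{7.1}$$

If $u$ is dihedral, evaluate (7.1) on the conjugates of $\sigma^m$. Either $s_0=s_{2m/\ell}$, or $\beta\in\{0,1\}$. In both cases two fibres at distance $m/\ell$ are linked. By Lemma 3.2(a), $f$ has a dihedral right factor of degree $\ell$.

If $u=X^p$, let $r$ be the right factor of $h$ of degree $\ell$ given by induction. If $r$ is cyclic, then $f\in\mathbb Q[X^\ell]$. Otherwise $\ell=8$, and we may take $r=D_8(Z,a)$ with $a\ne0$. Write $z_{im/8}=\zeta_8^i\omega+a\zeta_8^{-i}/\omega$. By (7.1),
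$$R(\omega)=z_{m/8}\,z_0^{-\beta}z_{m/4}^{\beta-1}$$
is a $p$th power in $\Omega_h$. The kernel of $r$ is a 2-group containing $\rho:\omega\mapsto\zeta_8\omega$. So the Kummer character of $R(\omega)$ kills the commutators of $\rho$ with $(G_h)_\omega$. Hence the divisor of $R$ modulo $p$ is invariant under $\omega\mapsto\zeta_8\omega$. But $R$ has order $1$ at the zeros of $z_{m/8}$, and order $0$ at the zeros of $z_{3m/8}$. This is a contradiction.

**Step 2. Suppose $X^2$ is the only indecomposable right factor.** Write $f=h(X^2)$, and define $K$ and $\chi_j$ as in §6.4. The fixed set $F$ of $\mu$ in $\mathbb Z/m$ has order $\ell/2$. On it $\chi(\mu)$ is $(0,1)$ or $(0,1,0,1)$. By $(\dagger)$, $\chi(\mu\kappa)$ is never constant on $F$.

Every translation-invariant subspace of $\mathbb F_2^F$ that contains a nonconstant vector contains $\chi(\mu)$. Therefore $\chi_j=\chi_0$ on $K$ for all $j\in F$. By Lemma 4.5, $f=h_1\circ(X^2+c)^2$. This suffices if $\ell=4$. If $\ell=8$ and $c\ne0$, then (6.2) and Lemma 3.2(a) give a dihedral right factor of degree $8$.

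Let $\ell=8$ and $f=h_1(X^4)$. Put $m_1=n/4$. Let $N$ be the kernel of $X^4$, with Kummer characters $\theta_j:N\to\mathbb Z/4$. We have shown that $\theta_{m_1/2}-\theta_0$ vanishes on $K$, which contains the squares in $N$. So this difference is even on $N$. We claim that it is zero.

Since $\mu$ fixes $\sqrt{-1}$, the value $\theta_j(\mu\kappa)$ is defined whenever $4j=0$ in $\mathbb Z/m_1$. Apply $(\dagger)$ to the elements $\mu\kappa\sigma^{im_1}$. It shows that the set of these values is invariant under adding $2$.

Suppose $\kappa\in N$ has $(\theta_{m_1/2}-\theta_0)(\kappa)=2$. If $4\nmid m_1$, then $\theta(\mu)=(0,2)$. So $\theta(\mu\kappa)$ is constant, a contradiction.

Otherwise label the four indices $0,1,2,3$, so that $\theta(\mu)=(0,1,2,3)$. The values of $\theta(\mu\kappa)$ at $0$ and $2$ agree. So the values at $1$ and $3$ have the same parity as these, and $(\theta_1-\theta_0)(\kappa)$ is odd. This holds for every such $\kappa$. Hence $(\theta_2-\theta_0)/2=\theta_1-\theta_0$ modulo $2$ on $N$. By translation, $(\theta_3-\theta_1)/2$ equals the same character. Thus $\theta(\mu\kappa)$ and $\theta(\kappa^2)$ both equal $(0,2,0,2)$ up to a constant. So $\theta(\mu\kappa^3)$ is constant, again a contradiction.

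This proves the claim. Lemma 4.5, applied to $h_1(X^4)$, now gives $f\in\mathbb Q[X^8]$.

**Step 3. If $b<0$, the factor is not dihedral.** Suppose it is. If $b=-2$, then by Lemma 2.2 the polynomials $f(\sqrt2X)$ and $f(\sqrt{-2}X)$ are Kronecker conjugate. So it suffices to treat $b=-1$.

Write $f=h\circ u$, where $u=D_M(X,a)$, $a\ne0$, and $M$ is maximal with $4\mid M$. Let $N$ be the kernel of $u$, and put $c=2a^{M/2}$. By Lemma 3.2(a), no two fibres are linked. So for $i\ne j$, some element $(\rho'\rho^{\pm1})^{M/4}$ acts trivially over $z_i$ and as $x\mapsto-x$ over $z_j$.

The roots over $z_j$ have the form $\zeta_M^i\omega+a\zeta_M^{-i}/\omega$. It follows that an element of $\tau\Gamma$ fixing $z_j$ acts over $z_j$ as a rotation exactly when it negates $\sqrt{z_j^2-c^2}$.

It suffices to find $\alpha\in\tau\Gamma$ that fixes just one or two $z_j$ and acts as a rotation over each. For then we multiply $\alpha$ by a power of $\rho$, and if necessary by an element as above. The result is the identity on one fibre and negates no root, contrary to $(\dagger)$.

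If $Z^2-c^2$ is a square in $\Omega_h$, Proposition 4.2(b) provides such an $\alpha$. Otherwise some $\alpha\in\tau N$ acts trivially over $z_0$. If $m=\deg h$ is odd, we are done. If $m$ is even, the only other fixed root of $h$ is $z_*=z_{m/2}$.

Let $\beta_j^\pm$ be the quadratic character of $\sqrt{z_j\pm c}$. We have $u+c=D_{M/2}(X,a)^2$, and $D_{M/2}$ is even. So $\beta_j^+$ vanishes on any element that fixes or negates a root over $z_j$. By $(\dagger)$, $\beta_*^+$ vanishes on every element of $\tau N$ that is trivial over $z_0$. Hence $\beta_*^+|_N$ factors through the dihedral group induced over $z_0$. It is nonzero on $\rho$, so it equals $\beta_0^+$ or $\beta_0^-$ on $N$.

The first possibility cannot occur, because $\beta_0^++\beta_*^+$ is $1$ at $\tau$ and $0$ at $\alpha$. In the second, conjugation by $\sigma^{m/2}$ also gives $\beta_0^+=\beta_*^-$ on $N$. So $\beta_0^++\beta_0^-$ and $\beta_*^++\beta_*^-$ agree on $N$, and both vanish at $\tau$. Therefore $\alpha$ is a rotation over $z_*$ as well. ∎

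## 8. End of the proofs

**Theorem 1.1.** We continue the induction of §6. By Proposition 6.1, after rational translations of the variables we have $g(X)=f(\beta X)$ for some $\beta\in\bar{\mathbb Q}$. By Lemma 2.1(c), after a rational rescaling we have $|\beta|\in\{1,\sqrt2\}$. Write $f=f_0(X^e)$ with $e$ maximal. Then $\beta^e\in\mathbb Q$.

If $e$ is odd, then $\beta^e=\pm1$, so $g=f(\pm X)$.

If $e$ is even, then $\beta^e\in\{\pm1,\pm2^{e/2}\}$. By Lemma 2.1(b), the left factors $f_0(X^2)$ and $f_0(\beta^eX^2)$ are Kronecker conjugate. If $\beta^e<0$, Proposition 7.1 makes $f_0$ even, contrary to the maximality of $e$. So $g=f$ or $g=f(\sqrt2X)$. In the latter case Proposition 7.1 gives $f=h\circ D_8(X,a)$, which is alternative 2. ∎

**Corollary 1.2.** Part (a) follows from Theorem 1.1 and Lemma 2.2.

In alternative 2, the degree $n$ is divisible by $8$, and the ratio of the leading coefficients lies in $2^{n/2}\mathbb Q^{\times n}$. This ratio is not an $n$th power even in $\mathbb Q_2$, which gives (b).

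Under the hypothesis of (c), $f$ and $g$ are Kronecker conjugate, so alternative 1 or 2 holds. Comparing 2-adically large values shows that the ratio of the leading coefficients is an $n$th power in $\mathbb Q_2$. This excludes alternative 2. ∎
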